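\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.4in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremannounce}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{elaboration}{Elaboration}
\numberwithin{equation}{section}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\tAlt}{\widetilde{\operatorname{Alt}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\RG}{\mathbf{R}\Gamma}

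\begin{document}
\title[Non-congruence subgroups]{The congruence subgroup problem for polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the automorphism group of $\mathbb{Z}[x_1,\ldots,x_n]$ does not have the congruence subgroup property for any $n\geq 3$. Its congruence kernel is not even finitely generated. The same holds over all rings of algebraic integers and all finite fields of odd order, and also for the tame subgroups. The reason is a reciprocity law: for odd $q$, the action of the Jacobian one automorphisms on $\mathbb{F}_q^n$ lifts to the double cover of the alternating group. We deduce it from an equivariant version of Grothendieck's trace formula.
\end{abstract}
\maketitle

In this paper we answer the congruence subgroup problem for the group of all polynomial automorphisms of affine space over $\mathbb{Z}$. For the linear automorphisms the answer is classical and positive in dimension $n\geq 3$. For the polynomial ones it is negative in each of these dimensions.\medskip

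Here is the question. Let $A$ be a commutative ring. We write $\Aut_n(A)$ for the group of automorphisms of $\mathbb{A}^n_A$ over $A$, and $\SAut_n(A)$ for those of Jacobian determinant one. Let $E_n(A)$ be the subgroup generated by the elementary maps
\[
x_i\longmapsto x_i+f(x_1,\ldots,\widehat{x_i},\ldots,x_n),
\]
with $f$ any polynomial. A subgroup $\Gamma\subseteq\Aut_n(A)$ permutes the finite set $S^n$ for every commutative $A$-algebra $S$ with finitely many elements. Call the kernel of this action $\Gamma(S)$. A \emph{congruence subgroup} is a subgroup containing some $\Gamma(S)$. For $\SL_n(\mathbb{Z})$ this is the usual notion. Is every subgroup of finite index a congruence subgroup? Equivalently, let $\widehat{\Gamma}$ be the profinite completion and $\overline{\Gamma}:=\varprojlim\Gamma/\Gamma(S)$. Is the \emph{congruence kernel} $C(\Gamma)$ in
\[
1\longrightarrow C(\Gamma)\longrightarrow\widehat{\Gamma}\longrightarrow\overline{\Gamma}\longrightarrow 1
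\]
trivial?

\begin{theoremannounce}\label{A}
Suppose $A$ has a finite field of odd order as a quotient. Let $n\geq 3$ and let $\Gamma$ be any group with $E_n(A)\subseteq\Gamma\subseteq\Aut_n(A)$. Then there is a continuous surjection
\[
C(\Gamma)\twoheadrightarrow\prod\nolimits_{\mathbb{N}}\mathbb{Z}/2 .
\]
\end{theoremannounce}

See \S\ref{s5}. The groups $\Aut_n(\mathbb{Z})$ and $\Aut_n(\mathbb{F}_q)$ are residually finite by Bass--Lubotzky \cite{BL}. Their actions on points over finite fields were studied by Maubach \cite{M}, Maubach--Rauf \cite{MR} and Caprace--Kassabov \cite{CK}. All quotients arising from such actions are congruence quotients. As far as we know, it was open for every $n\geq 3$ whether there are any others. The analogous question for automorphism groups of groups has been treated, for example, in \cite{As} and \cite{BEL}.

Recall what happens for $\SL_n$ with $n\geq 3$ over the integers of a number field. The congruence kernel is finite. It is non-trivial exactly when the field is totally imaginary, and then the extra quotients come from power reciprocity \cite{Ku}, \cite{BMS}. In other words, a central extension which is non-trivial locally splits over the global group. Our extra quotients have a similar origin. Write $\tAlt(\Omega)$ for Schur's double cover of the alternating group of a finite set $\Omega$.

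\begin{theoremannounce}[Reciprocity Law]\label{B}
Let $q$ be odd and $n\geq 2$. Then $\SAut_n(\mathbb{F}_q)$ acts on $\mathbb{F}_q^n$ by even permutations, and this action lifts to a homomorphism
\[
\SAut_n(\mathbb{F}_q)\longrightarrow\tAlt(\mathbb{F}_q^n).
\]
\end{theoremannounce}

We prove this in \S\ref{s4}. There is a separate law for each finite field, and this is why the congruence kernel is infinite. For instance, for every odd prime $p$ and $n\geq 3$, the group $\tAlt(\mathbb{F}_p^n)$ is a non-congruence quotient of $\SAut_n(\mathbb{Z})$. This will be Corollary \ref{cor_quot}.

We use no generators or relations for $\SAut_n(\mathbb{F}_q)$. Instead, we show that the obstruction to lifting can be read off from \'etale cohomology. If a finite group $Q$ acts freely on a finite set $Z$, and a group $\Gamma$ acts on $Z$ commuting with $Q$, there is a transfer map $\theta_Z\colon H_*(\Gamma,\mathbb{F}_\ell)\to H_*(Q,\mathbb{F}_\ell)$.

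\begin{theoremannounce}\label{C}
Let $Y\to U$ be a $Q$-torsor of varieties over $\mathbb{F}_q$, and let an arbitrary group $\Gamma$ act on $Y$ over $\mathbb{F}_q$, commuting with $Q$. Suppose $\ell\nmid q$. Then $\theta_{Y(\mathbb{F}_q)}$ is, in all degrees, a component of the $\Gamma$-equivariant trace of Frobenius on the perfect complex of $\mathbb{F}_\ell[Q]$-modules $\RG_c(\overline{Y},\mathbb{F}_\ell)$.
\end{theoremannounce}

The precise form is Theorem \ref{thm_trace}. In degree zero it is Grothendieck's trace formula with non-commutative coefficients \cite{De}, which we use as an input. Degree one resembles the sign-gyration condition of Boyle and Krieger in symbolic dynamics \cite{BK}. We need degree two.

Our framework is that of categorical traces \cite{HSS}, \cite{GKRV}. The closest earlier results we know of are the homotopy-level comparison of local terms by Gaitsgory--Varshavsky \cite{GV}, which has rational coefficients, and the relative Lefschetz--Verdier formula of Lu--Zheng \cite{LuZ}. Lifting point counts and traces of Frobenius to higher homotopy is also the theme of Campbell--Wolfson--Zakharevich \cite{CWZ}.\medskip

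\begin{center}
$-$ \textit{Extensions and limits} $-$\medskip
\end{center}

The phenomenon is not confined to affine space. For any quasi-projective variety over $\mathbb{F}_q$ with $q$ odd, the obstruction class of the action on $\mathbb{F}_{q^d}$-points is periodic in $d$. This extends Theorem \ref{A} to cylinders $X\times\mathbb{A}^3$, see Appendix \ref{app}.

We do \emph{not} determine the whole congruence kernel. Moreover, a finitely generated ring satisfies the hypothesis of Theorem \ref{A} if and only if $2$ is not nilpotent in it. In particular, we prove nothing about fields of characteristic two.

\section{The argument in outline}\label{s1}

This section is informal. The rigorous treatment begins in \S\ref{s2}.

One should think of $\overline{\Gamma}$ as an adelic group. A polynomial ring over $\mathbb{Z}$ has no interesting idempotents, but its profinite completion has one for each maximal ideal. Elementary maps with such coefficients move the points near a single line and nothing else. Their commutators are $3$-cycles. In this way we find involutions $u\in\overline{\Gamma}$ whose action on $\mathbb{F}_q^n$ only has lifts of order four in $\tAlt(\mathbb{F}_q^n)$. So the action of $\overline{\Gamma}$ does not lift. If the action of $\Gamma$ does, then the square of any preimage of $u$ in $\widehat{\Gamma}$ is a non-trivial element of $C(\Gamma)$.

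Why should the action of $\Gamma$ lift? The obstruction is the second Stiefel--Whitney class of the permutation representation. It is a transfer from the set of four-element subsets of $\mathbb{F}_q^n$, so it is a sum of local terms over rational points of a configuration space. We want to compute this sum by the trace formula. On the cohomological side we may then deform all automorphisms fixing the origin to their linear parts. For the linear group the obstruction vanishes.

The difficulty is that the trace formula is an equality of numbers, while we need an equality which is coherent for the action of $\Gamma$. Its usual proofs choose a fibration into curves or a compactification, and $\Gamma$ respects neither. We get around this by attaching to each variety $U$ a chain complex $T(U)$ with the following properties:

\begin{itemize}
\item[\textbf{(a)}] A constructible sheaf on $U$ has a class in $T(U)$, functorially in all symmetries.
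\item[\textbf{(b)}] The two sides of the trace formula are chain maps $T(U)\to\mathbb{F}_\ell$, again functorially in all symmetries.
\item[\textbf{(c)}] The homology of $T(U)$ is concentrated in degree zero.
\end{itemize}

Properties (a) and (b) are formal. Property (c) is arithmetic. It holds because, in the absolute Galois group of a function field, no geometric $\ell$-element commutes with a lift of Frobenius. By (c), a homotopy between the two maps in (b) is unique if it exists. It is therefore automatically compatible with $\Gamma$.

\section{Setting things up}\label{s2}

Fix a prime $\ell$ and put $\Lambda:=\mathbb{F}_\ell$. Group homology and Hochschild homology are taken over $\Lambda$. For a profinite set $\Phi$ we write $\mathcal{C}(\Phi)$ for the locally constant functions $\Phi\to\Lambda$.

\subsection{Traces of functors}

A \emph{pair} $(\mathsf{D},\varphi)$ consists of a compactly generated $\Lambda$-linear stable $\infty$-category and a $\Lambda$-linear autoequivalence. A morphism of pairs $(\mathsf{D},\varphi)\to(\mathsf{D}',\varphi')$ is a $\Lambda$-linear functor $\omega$ preserving colimits and compact objects, together with an equivalence $\iota\colon\omega\varphi\simeq\varphi'\omega$.

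Such a category $\mathsf{D}$ is dualizable. So every colimit preserving $\Lambda$-linear endofunctor $\psi$ has a trace
\[
\Tr(\psi)=\operatorname{ev}\circ(\psi\otimes\id)\circ\operatorname{coev}\in D(\Lambda).
\]
For a pair, $\Tr(\varphi)$ is the Hochschild complex of the category of compact objects with coefficients in the bimodule $\operatorname{Hom}(-,\varphi-)$. We use the following standard facts, see \cite[\S\S 2--5]{HSS} and \cite[\S 3]{GKRV}.

\begin{itemize}
\item[(T1)] The trace is a symmetric monoidal functor from the $\infty$-category of pairs to $D(\Lambda)$. For a $\Lambda$-algebra $R$, it sends the derived category of right modules $(D(R),\id)$ to the Hochschild complex $\HH(R)$.
\item[(T2)] It preserves filtered colimits, and it sends localization sequences of pairs to fiber sequences.
\item[(T3)] If $\omega^{r}$ denotes the right adjoint of $\omega$, the map induced by $(\omega,\iota)$ is
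\[
\Tr(\varphi)\xrightarrow{\text{unit}}\Tr(\omega^{r}\omega\varphi)\simeq\Tr(\omega\varphi\omega^{r})\overset{\iota}{\simeq}\Tr(\varphi'\omega\omega^{r})\xrightarrow{\text{counit}}\Tr(\varphi').
\]
\end{itemize}

\subsection{Classes of equivariant objects}

A compact object $M$ with an equivalence $f\colon M\simeq\varphi M$ is the same as a morphism from the unit pair $(D(\Lambda),\id)$. It thus has a class $[M,f]\colon\Lambda\to\Tr(\varphi)$. Suppose a group $\Gamma$ acts on the pair and $(M,f)$ is equivariant. Then by functoriality $[M,f]$ is a morphism in $\operatorname{Fun}(B\Gamma,D(\Lambda))=D(\Lambda[\Gamma])$.

In particular, take the pair $(D(R),\id)$ with the trivial action. A perfect complex $M$ with an action of $\Gamma$ and an equivariant automorphism $f$ then defines a map
\[
\chi(M,f)\colon H_*(\Gamma)\longrightarrow\HH_*(R).
\]
It depends only on the isomorphism class of $(M,f)$ in the homotopy category of $\Gamma$-equivariant complexes. In degree zero it is the Hattori--Stallings trace of $f$. If $M=R^N$ is a free module, it is the Dennis trace map \cite[\S 8.4]{Lo}, twisted by $f$:
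\begin{equation}\label{dennis}
[g_1|\cdots|g_m]\longmapsto\operatorname{tr}\left(f(g_1\cdots g_m)^{-1}\otimes g_1\otimes\cdots\otimes g_m\right).
\end{equation}
Here $\operatorname{tr}(a^0\otimes\cdots\otimes a^m)=\sum a^0_{i_0i_1}\otimes a^1_{i_1i_2}\otimes\cdots\otimes a^m_{i_mi_0}$ for matrices $a^j$.

\subsection{Explicit structure for permutation modules}

Let $Q$ be a finite group and $Z$ a finite free right $Q$-set with a commuting left action of $\Gamma$. Pick a point $z_u$ in each orbit $u\in Z/Q$. For any $Q$-equivariant permutation $g$, define $c(g,u)\in Q$ by $gz_u=z_{gu}c(g,u)$.

\begin{definition}
The \emph{transfer} $\theta_Z\colon H_*(\Gamma)\to H_*(Q)$ is given on bar complexes by
\[
[g_1|\cdots|g_m]\longmapsto\sum_{u\in Z/Q}\left[c(g_1,g_2\cdots g_mu)\,|\cdots|\,c(g_m,u)\right].
\]
\end{definition}

By the usual cochain formula for corestriction, the dual map is
\begin{equation}\label{cores}
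\theta_Z^*(\alpha)=\sum_{u}\operatorname{cor}_{\Gamma_u}^{\Gamma}\left(c(-,u)^*\alpha\right),
\end{equation}
where $u$ runs through representatives of the $\Gamma$-orbits in $Z/Q$ and $\Gamma_u$ is the stabilizer.

The Hochschild complex of $\Lambda[Q]$ splits according to the conjugacy class of the product $a_0\cdots a_m$ of a chain $a_0\otimes\cdots\otimes a_m$ of group elements. Dropping $a_0$ identifies the summand of the trivial class with the bar complex of $Q$. We write $\operatorname{pr}\colon\HH_*(\Lambda[Q])\to H_*(Q)$ for the projection.

\begin{lemma}\label{lem_local}
Let $f$ be a permutation of $Z$ which commutes with $\Gamma$ and $Q$ and preserves each $Q$-orbit. Let $Z^f$ be its fixed set. Then $\operatorname{pr}\circ\chi(\Lambda[Z],f)=\theta_{Z^f}$.
\end{lemma}

\begin{proof}
In the basis $(z_u)$ all matrices in Equation \ref{dennis} are monomial with entries in $Q$, and $f$ is diagonal. So there is exactly one non-zero term for each value $i_0=u$. Its last $m$ factors are $c(g_1,g_2\cdots g_mu),\ldots,c(g_m,u)$, and the product of all its factors is $c(f,u)$. The term survives $\operatorname{pr}$ if and only if $c(f,u)=1$, that is, if and only if the orbit $u$ lies in $Z^f$.
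\end{proof}

Now let $\Gamma$ act on a finite set $\Omega$. We write $w_i(\Omega)\in H^i(\Gamma,\mathbb{F}_2)$ for the Stiefel--Whitney classes of the real permutation representation. We recall the following from \cite[\S\S 1.5, 2.3]{Se}.

The class $w_1$ is the sign. The group $H^2(\Sym(\Omega),\mathbb{F}_2)$ is spanned by $w_1^2$ and $w_2$, and $w_2=0$ if $|\Omega|<4$. On $\Alt(\Omega)$, the class $w_2$ defines the double cover $\tAlt(\Omega)$, which is the pullback of the spin group. A product of $2d$ disjoint transpositions with $d$ odd lifts to elements whose square is the central element $-1$.

Let $\Omega^{(r)}$ be the free $\mathfrak{S}_r$-set of $r$-tuples of distinct elements of $\Omega$.

\begin{lemma}\label{lem_SW}
Let $\ell=2$ and $i\in\{1,2\}$. Then $w_i(\Omega)=\theta^*_{\Omega^{(2i)}}\left(w_i(\{1,\ldots,2i\})\right)$.
\end{lemma}

\begin{proof}
By naturality we may assume $\Gamma=\Sym(\Omega)$. By the facts just recalled, it suffices to compare both sides on two subgroups $B$. The first is generated by a transposition. The second, needed only if $i=2$ and $|\Omega|\geq 4$, is a Klein four-group acting regularly on four points and fixing the others. On the latter, $w_1=0$ and $w_2\neq 0$.

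In an elementary abelian $2$-group, corestriction from a proper subgroup vanishes, because restriction is surjective and the index is even. So by Equation \ref{cores} the right-hand side restricts to $\sum w_i(\Omega')$, summed over the $B$-stable subsets $\Omega'\subseteq\Omega$ with $2i$ elements. Subsets on which $B$ acts trivially contribute zero.

For a transposition and $i=1$, and for the four-group and $i=2$, only the support of $B$ remains. It contributes $w_i(\Omega)$. For a transposition and $i=2$, all terms vanish, and so does $w_2(\Omega)$.
\end{proof}

\subsection{Sheaves}

Let $k=\mathbb{F}_q$ with $\ell\nmid q$. Let $k_d\subset\overline{k}$ be the extension of degree $d$, and $\sigma\in\Gal(\overline{k}/k)$ the geometric Frobenius. A \emph{variety} is a separated $k$-scheme $U$ of finite type, and $\overline{U}:=U\otimes_k\overline{k}$.

Let $D(\overline{U})$ be the derived $\infty$-category of \'etale sheaves of $\Lambda$-modules. It is compactly generated, and its compact objects are the constructible complexes \cite[\S 6.4]{BS}. We use the six operations in their $\infty$-categorical form \cite{LZ}. In particular, they and their base change equivalences are compatible with group actions.

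The Galois action on $\overline{U}$ gives an autoequivalence $\varphi$ of $D(\overline{U})$. Any complex $M$ pulled back from $U$ comes with an equivalence $M\simeq\varphi M$. We fix the direction of $\varphi$ so that, for $U=\Spec k$, this equivalence is the action of $\sigma$.

\begin{definition}
We define $T(U)$ as the trace of the pair $(D(\overline{U}),\varphi)$. We write
\[
\operatorname{glob},\ \operatorname{loc}\colon T(U)\longrightarrow\Lambda
\]
for the maps induced by the morphisms of pairs $M\mapsto\RG_c(\overline{U},M)$ and $M\mapsto\bigoplus_{u\in U(k)}M_{\overline{u}}$.
\end{definition}

If $\Gamma$ acts on $U$ over $k$, it acts on the pair, and both maps are $\Gamma$-equivariant for the trivial action on $\Lambda$.

Let $\pi\colon Y\to U$ be a right torsor under a finite group $Q$. Put $R:=\Lambda[Q]$ and $\mathcal{L}_Y:=\pi_!\Lambda$. This is a sheaf of right $R$-modules which is \'etale locally free of rank one. Hence its sheaf $\operatorname{Hom}$ over $R$ commutes with colimits, as does $\RG(\overline{U},-)$. So $\mathcal{L}_Y$ is a compact object of $D(\overline{U})\otimes D(R)$, and by (T1) it has a class
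\begin{equation}\label{class}
[\mathcal{L}_Y]\colon\Lambda\longrightarrow T(U)\otimes\HH(R).
\end{equation}
We shall use the trace formula in the following form \cite[Rapport, Th\'eor\`eme 4.10]{De}.

\begin{theorem}[Grothendieck]\label{thm_G}
In $\HH_0(R)=R/[R,R]$ we have
\[
\operatorname{tr}_R\left(\sigma\mid\RG_c(\overline{U},\mathcal{L}_Y)\right)=\sum_{u\in U(k)}\operatorname{tr}_R\left(\sigma\mid(\mathcal{L}_Y)_{\overline{u}}\right).
\]
\end{theorem}

\section{Localization and what it implies}\label{s3}

We now establish property (c) of \S\ref{s1}. We also need generators for $H_0T(U)$.

\begin{definition}
Let $j\colon W\to U$ be a locally closed subvariety, $Y\to W$ a torsor under a finite group $Q$, and $\lambda\colon Q\to\Lambda$ a class function. Regard $\lambda$ as a map $\HH(\Lambda[Q])\to\Lambda$. We call
\[
(j_!\otimes\lambda)\circ[\mathcal{L}_Y]\in H_0T(U)
\]
a \emph{torsor class}.
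\end{definition}

\begin{proposition}\label{prop_discrete}
For every variety $U$ we have $H_iT(U)=0$ for $i\neq 0$, and $H_0T(U)$ is spanned by torsor classes.
\end{proposition}

The work happens at generic points, and we do it in three lemmas. Let $K/k$ be a finitely generated field extension in which $k$ is algebraically closed. Put
\[
\mathcal{G}:=\Gal(K^{\mathrm{sep}}/K),\qquad G:=\Gal(K^{\mathrm{sep}}/K\overline{k}).
\]
Let $\Phi\subset\mathcal{G}$ be the coset of $G$ consisting of the lifts of $\sigma$. The group $G$ acts on $\Phi$ by conjugation. The first lemma is a familiar use of Kummer theory on abelian subgroups of absolute Galois groups.

\begin{lemma}\label{lem_cent}
No non-trivial closed pro-$\ell$ subgroup of $G$ commutes with an element of $\Phi$.
\end{lemma}

\begin{proof}
Suppose $\tau\in G$ generates a non-trivial pro-$\ell$ group and commutes with $\gamma\in\Phi$. Put $\delta:=\gamma^{\ell-1}$. The closed subgroup generated by $\gamma$ maps isomorphically onto $\Gal(\overline{k}/k)$, so it meets $G$ trivially. Hence $\tau$ and $\delta$ generate a direct product $H=\overline{\langle\tau\rangle}\times\overline{\langle\delta\rangle}$.

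The fixed field $E$ of $H$ contains $\mu_\ell$, and there is a character $H\to\mu_\ell$ which is non-trivial on $\tau$. By Kummer theory there is $a\in E^\times$ whose $\ell$-th roots are moved by $\tau$.

Let $r\geq 1$ and let $b$ be an $\ell^r$-th root of $a$. Then $\tau b=\zeta b$ for a \emph{primitive} $\ell^r$-th root of unity $\zeta$, and $\delta b=\zeta'b$ for some root of unity $\zeta'$. As $\tau$ fixes all roots of unity, we get
\[
\zeta'\zeta b=\tau\delta b=\delta\tau b=\delta(\zeta)\zeta'b .
\]
So $\delta$ fixes $\zeta$. Thus the finite field $k_{\ell-1}$ contains a primitive $\ell^r$-th root of unity for every $r$, which is absurd.
\end{proof}

\begin{lemma}\label{lem_acyclic}
We have $H^i(G,\mathcal{C}(\Phi))=0$ for $i>0$.
\end{lemma}

\begin{proof}
Restriction to a Sylow $\ell$-subgroup $P\subseteq G$ is injective. By Lemma \ref{lem_cent}, $P$ acts freely on $\Phi$. A free action of a profinite group on a profinite set admits a continuous section \cite[Lemma 5.6.5]{RZ}. So $\Phi\cong P\times(P\backslash\Phi)$. Hence $\mathcal{C}(\Phi)$ is a coinduced $P$-module, and therefore acyclic.
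\end{proof}

For $\eta=\Spec K$ we define $T(\eta)$ and its torsor classes exactly as for varieties.

\begin{lemma}\label{lem_generic}
The complex $T(\eta)$ is concentrated in degree zero, and $H_0T(\eta)$ is spanned by torsor classes.
\end{lemma}

\begin{proof}
(Step 1) The category $D(\overline{\eta})$ is the derived category $D(G)$ of discrete $\Lambda[G]$-modules. Fix $\gamma_0\in\Phi$. We may describe $\varphi M$ as $M$ with $h\in G$ acting through $\gamma_0h\gamma_0^{-1}$. For a $\mathcal{G}$-module $M$, the equivalence $M\simeq\varphi M$ is then the action of $\gamma_0$.

As $G$ has finite $\ell$-cohomological dimension, the finite modules are compact generators of $D(G)$, and likewise for $G\times G$. The external product
\[
D(G)\otimes D(G)\longrightarrow D(G\times G)
\]
is an equivalence. Indeed, it is fully faithful by the K\"unneth formula, and every simple $G\times G$-module is a summand of an external product of simple modules.

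Finite modules are dualizable and the unit is compact, so $D(G)$ is rigid. Hence it is self-dual \cite[Ch.~1, \S 9]{GR}. The evaluation is $\RG(G,-)$ for the diagonal copy of $G$. The coevaluation is the module coinduced from the trivial module of the diagonal, which is $\mathcal{C}(G)$ with its two-sided action. Put $N:=(\varphi\otimes\id)\,\mathcal{C}(G)$. The diagonal acts on $N$ by $\gamma_0$-twisted conjugation, so $N\cong\mathcal{C}(\Phi)$ as a $G$-module. Thus
\[
T(\eta)\simeq\RG(G,N)\simeq\RG(G,\mathcal{C}(\Phi)).
\]
By Lemma \ref{lem_acyclic} this is concentrated in degree zero.

(Step 2) Let $\omega\colon D(G)\to D(\Lambda)$ be the forgetful functor. For $\gamma=g\gamma_0\in\Phi$, let $\iota_\gamma\colon\omega\varphi\simeq\omega$ be the action of $g$. The morphism of pairs $(\omega,\iota_\gamma)$ induces a linear form
\[
e_\gamma\colon H_0T(\eta)\longrightarrow\Lambda .
\]
The action of $h\in G$ on $\omega$ is an isomorphism from $(\omega,\iota_\gamma)$ to $(\omega,\iota_{h\gamma h^{-1}})$. So for each $x\in H_0T(\eta)$, the function $\gamma\mapsto e_\gamma(x)$ is invariant under conjugation by $G$.

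We claim that this function is locally constant, and non-zero if $x\neq 0$. Use (T3). The right adjoint $\omega^r$ is coinduction. So the first arrow in (T3) is $\RG(G,-)$ applied to the unit map
\[
N\longrightarrow\operatorname{Coind}_{1\times G}^{G\times G}N .
\]
This is an injection of modules, hence injective on $H^0(G,-)$. It does not depend on $\gamma$. Following it by the two equivalences in (T3) for $\gamma_0$, we get an injection $x\mapsto F_x$ of $H_0T(\eta)$ into $\omega\omega^r(\Lambda)=\mathcal{C}(G)$. The counit is evaluation at $1$, and $\iota_{g\gamma_0}=g\circ\iota_{\gamma_0}$. Therefore
\[
e_{g\gamma_0}(x)=(gF_x)(1)=F_x(g).
\]
This proves the claim. We have embedded $H_0T(\eta)$ into $\mathcal{C}(\Phi)^G$.

(Step 3) It remains to see that torsor classes already give all of $\mathcal{C}(\Phi)^G$. Let $Q$ be a finite quotient of $\mathcal{G}$. The stalk of the sheaf attached to the corresponding torsor is the right module $\Lambda[Q]$, on which $\gamma$ acts by left multiplication. Hence $e_\gamma$ sends the torsor class of a class function $\lambda$ to $\lambda(\gamma)$.

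Now take any $F\in\mathcal{C}(\Phi)^G$. It is invariant under conjugation by all of $\mathcal{G}$, since $\mathcal{G}=G\cdot\overline{\langle\gamma\rangle}$ for each $\gamma\in\Phi$. Being locally constant, it factors through the image of $\Phi$ in some finite quotient $Q$. Extending it by zero, we get a class function $\lambda$ on $Q$ whose torsor class maps to $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_discrete}]
We argue by noetherian induction, the empty variety being trivial. Let $\eta$ be a generic point of $U$. For an open neighborhood $V$ of $\eta$ with closed complement $Z$, we have the localization sequence of pairs
\[
D(\overline{Z})\longrightarrow D(\overline{U})\longrightarrow D(\overline{V}).
\]
As $V$ shrinks, the colimit of the categories of constructible complexes on $\overline{V}$ is the one on $\overline{\eta}$. By (T2) we obtain a fiber sequence
\[
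\varinjlim\nolimits_Z T(Z)\longrightarrow T(U)\longrightarrow T(\eta).
\]
By induction, the left term is concentrated in degree zero and spanned by torsor classes. These map to torsor classes of $U$.

If $k$ is not algebraically closed in the residue field of $\eta$, then $\overline{\eta}$ consists of several points, which $\varphi$ permutes without a fixed point. There are no morphisms between sheaves on different points, so $T(\eta)=0$. Otherwise Lemma \ref{lem_generic} applies. Every torsor over $\eta$ spreads out to some $V$, so the torsor classes of $\eta$ lift to torsor classes of $U$. In both cases the claim follows from the long exact sequence.
\end{proof}

\begin{theorem}[Equivariant Trace Formula]\label{thm_trace}
Let $\pi\colon Y\to U$ be a $Q$-torsor of varieties over $k$. Let $\Gamma$ act on $Y$ by $k$-automorphisms commuting with $Q$. Then
\[
\theta_{Y(k)}=\operatorname{pr}\circ\chi\left(\RG_c(\overline{Y},\Lambda),\sigma\right)
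\]
as maps $H_*(\Gamma)\to H_*(Q)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm_G}, applied to all torsors over all subvarieties $W$, the maps $\operatorname{glob}$ and $\operatorname{loc}$ agree on torsor classes. By Proposition \ref{prop_discrete} they agree on all of $H_0T(U)$.

Both are morphisms in $D(\Lambda[\Gamma])$. By the same proposition, their source and target are concentrated in degree zero. A morphism between such objects is just a homomorphism of $\Lambda[\Gamma]$-modules. Hence $\operatorname{glob}=\operatorname{loc}$ in $D(\Lambda[\Gamma])$.

The sheaf $\mathcal{L}_Y$ is $\Gamma$-equivariant, so its class in Equation \ref{class} is a morphism in $D(\Lambda[\Gamma])$ as well. Composing it with $\operatorname{glob}\otimes\id$ and with $\operatorname{loc}\otimes\id$, we get from (T1) that
\[
\chi\left(\RG_c(\overline{Y},\Lambda),\sigma\right)=\chi(\Lambda[Z],\sigma),\qquad Z:=\pi^{-1}(U(k))\subseteq Y(\overline{k}).
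\]
Since $Z^\sigma=Y(k)$, Lemma \ref{lem_local} finishes the proof.
\end{proof}

\section{Proof of the reciprocity law}\label{s4}

In this section $q$ is odd, $\ell=2$ and $n\geq 2$. Let $\Gamma_0\subset\SAut_n(k)$ be the stabilizer of the origin. It acts on $\mathbb{A}^n$ in two ways: as given, and through the derivative at the origin, $\Gamma_0\to\SL_n(k)$. We call the latter the linear action.

\begin{proposition}\label{prop_lin}
The two actions of $\Gamma_0$ on the set $k^n$ have the same classes $w_1$ and $w_2$.
\end{proposition}

\begin{proof}
(Step 1) Let $r\in\{2,4\}$. Let $Y\subset(\mathbb{A}^n)^r$ be the variety of $r$-tuples of distinct points and $Q:=\mathfrak{S}_r$. Then $Y\to Y/Q$ is a torsor and $Y(k)=(k^n)^{(r)}$. By Lemma \ref{lem_SW} and Theorem \ref{thm_trace}, it suffices to show that the two actions give isomorphic complexes $\RG_c(\overline{Y},\Lambda)$, compatibly with $\Gamma_0$, $Q$ and $\sigma$.

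(Step 2) We use Alexander's trick. For $g\in\Gamma_0$, the expression
\[
g_t(x):=t^{-1}g(tx)
\]
is polynomial in $t$ and $x$, and $(gh)_t=g_th_t$. So $\Gamma_0\times Q$ acts on $Y\times\mathbb{A}^1$ over the $t$-line $\mathbb{A}^1_k$. The fiber over $t=1$ carries the given action, and the fiber over $t=0$ carries the linear one.

Let $\mathcal{M}$ be the derived direct image with compact supports of $\Lambda$ along $Y\times\mathbb{A}^1\to\mathbb{A}^1$. It is a complex of \'etale sheaves on $\mathbb{A}^1_k$ with an action of $\Gamma_0\times Q$. Write $a\colon\mathbb{A}^1_k\to\Spec k$. The counit
\[
a^*Ra_*\mathcal{M}\longrightarrow\mathcal{M}
\]
is equivariant. We claim that it is an equivalence, and this can be checked after forgetting the action. By base change, the underlying complex of $\mathcal{M}$ is pulled back from $\Spec k$. So the claim follows from homotopy invariance, $Ra_*a^*\simeq\id$.

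Thus the fibers of $\mathcal{M}$ at $0$ and at $1$ are both equivalent to $Ra_*\mathcal{M}$, as equivariant complexes on $\Spec k$. By base change, they are the two complexes of Step 1. The equivalence respects $\sigma$ because it is defined over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For odd $q$, the abelianization and the Schur multiplier of $\SL_n(\mathbb{F}_q)$ have odd order \cite{St}. In fact both are trivial for $n\geq 3$. Hence $H^1$ and $H^2$ of $\SL_n(k)$ with coefficients in $\mathbb{F}_2$ vanish. By Proposition \ref{prop_lin}, the classes $w_1(k^n)$ and $w_2(k^n)$ vanish on $\Gamma_0$.

The translations act transitively on $k^n$, so $\Gamma_0$ has the odd index $q^n$ in $\SAut_n(k)$. Restriction to $\Gamma_0$ is therefore injective on cohomology with coefficients in $\mathbb{F}_2$. So both classes vanish on $\SAut_n(k)$. The vanishing of $w_1$ says that the action is even, and the vanishing of $w_2$ says that it lifts.
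\end{proof}

\section{Idempotents and the congruence kernel}\label{s5}

Let $A$, $n$ and $\Gamma$ be as in Theorem \ref{A}. Fix a surjection $A\to k$ onto a finite field of odd order. This makes each $k_d$ an $A$-algebra.

A finite ring is a product of local ones. So $\overline{\Gamma}$ is the closure of the image of $\Gamma$ in $\prod_S\Sym(S^n)$, where $S$ runs through the isomorphism classes of finite local $A$-algebras. In particular, $\overline{\Gamma}$ acts faithfully on $\Omega:=\coprod_SS^n$.

The commutator in the next proof is the one which Maubach and Rauf use to produce $3$-cycles over finite fields \cite[\S 5]{MR}. We need it over all finite rings at once.

\begin{lemma}\label{lem_inv}
For each $d\geq 1$ there is a subgroup of $\overline{\Gamma}$ isomorphic to $\Alt(4)$ with the following action on $k_e^n$. If $d\mid e$, it has $d$ orbits of size four and fixes all other points. If $d\nmid e$, it acts trivially.
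\end{lemma}

\begin{proof}
(Step 1) Pick $b$ with $k_d=k(b)$. Let $S$ be a finite local $A$-algebra with residue field $\kappa$. Call a tuple of elements of $S$ \emph{special} if there is an $A$-algebra map $k_d\to\kappa$ such that all entries reduce to the image of $b$. For $y\in S^{n-1}$, put $\varepsilon(y):=1$ if $y$ is special, and $\varepsilon(y):=0$ otherwise.

On any finite list of algebras $S$, the function $\varepsilon$ is given by a single polynomial in $A[y_1,\ldots,y_{n-1}]$. To see this, let $\mathfrak{m}$ be the kernel of the surjection $A[y]\to k_d$ sending all $y_j$ to $b$. A point is special if and only if evaluation at it sends $\mathfrak{m}$ into the maximal ideal of $S$. Evaluation at all points of all algebras on our list factors through a finite quotient of $A[y]$. Take a polynomial which lifts the idempotent of the local factor at $\mathfrak{m}$ of this quotient, or take zero if there is no such factor.

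Let $v_1,\ldots,v_n$ be the standard basis vectors. It follows that the permutations
\[
s_i(x):=x+\varepsilon(x_1,\ldots,\widehat{x_i},\ldots,x_n)\,v_i\qquad(i=1,2,3)
\]
of $\Omega$ are limits of elementary maps. So they lie in $\overline{\Gamma}$.

(Step 2) Let $\Omega_i$ be the support of $s_i$, and let $\Delta\subset\Omega$ be the set of special $n$-tuples. Suppose $i\neq j$. As $n\geq 3$, there is a third coordinate, which enters the conditions for both $\Omega_i$ and $\Omega_j$. Comparing the other coordinates with it, we see that
\[
\Omega_i\cap\Omega_j=\Delta\qquad\text{and}\qquad(\Delta\pm v_i)\cap\Omega_j=\varnothing .
\]
Since $\Delta+v_i\subseteq\Omega_i$, the four sets $\Delta$, $\Delta+v_1$, $\Delta+v_2$, $\Delta+v_3$ are pairwise disjoint. It also follows that $s_is_js_i^{-1}s_j^{-1}$ acts by
\[
x\longmapsto x+v_i\longmapsto x+v_j\longmapsto x\qquad\text{for all }x\in\Delta .
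\]
It fixes all other points. Indeed, for these, at most one of $s_i$, $s_j$ moves the point in the course of the computation.

Identify the union of the four sets with $\Delta\times\{0,1,2,3\}$. The commutators for $(i,j)=(1,2)$ and $(1,3)$ act on the second factor only, by the cycles $(0\,1\,2)$ and $(0\,1\,3)$. As the action on $\Omega$ is faithful, they generate a copy of $\Alt(4)$.

Finally, $\Delta\cap k_e^n$ is in bijection with the set of $k$-embeddings $k_d\to k_e$. It has $d$ elements if $d\mid e$, and it is empty otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(Step 1) The Jacobian determinant of the reduction to $k$ is a homomorphism $\Gamma\to k^\times$. Its kernel contains $E_n(A)$. It also contains $\Gamma(k[t]/t^2)$, so it is a congruence subgroup and has the same congruence kernel as $\Gamma$. We may therefore assume that $\Gamma$ maps to $\SAut_n(k)$.

(Step 2) Apply Theorem \ref{B} over $k_d$. We get a continuous homomorphism
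\[
\rho_d\colon\widehat{\Gamma}\longrightarrow\tAlt(k_d^n)
\]
lifting the action on $k_d^n$. As $C(\Gamma)$ acts trivially on $k_d^n$, it is sent to the central subgroup $\{\pm1\}$. Letting $d$ run through the odd primes, we obtain
\[
\rho\colon C(\Gamma)\longrightarrow\prod\nolimits_{d}\{\pm1\}.
\]

(Step 3) Let $u_d\in\overline{\Gamma}$ be an involution in the subgroup of Lemma \ref{lem_inv}, and let $\widehat{u}_d\in\widehat{\Gamma}$ be any preimage. Then $\widehat{u}_d^{\,2}\in C(\Gamma)$.

On $k_d^n$, the element $u_d$ is a product of $2d$ disjoint transpositions. Since $d$ is odd, $\rho_d(\widehat{u}_d)^2=-1$. For any other odd prime $e$, it acts trivially on $k_e^n$. So $\rho_e(\widehat{u}_d)=\pm1$ and $\rho_e(\widehat{u}_d)^2=1$.

Thus the image of $\rho$ contains each factor of the product. It is also compact, so $\rho$ is surjective.
\end{proof}

\begin{corollary}\label{cor_quot}
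Let $n\geq 3$ and let $p$ be an odd prime. There is a surjection $\SAut_n(\mathbb{Z})\to\tAlt(\mathbb{F}_p^n)$ whose kernel is not a congruence subgroup.
\end{corollary}

\begin{proof}
Take $k=\mathbb{F}_p$ and the homomorphism $\rho_1$. The action on $\mathbb{F}_p^n$ is doubly transitive, already for the affine maps. Its image contains a $3$-cycle by Lemma \ref{lem_inv} with $d=1$. By Jordan's theorem the image is $\Alt(\mathbb{F}_p^n)$. As the double cover does not split, $\rho_1$ is surjective. As in Step 3 above, $\rho_1(\widehat{u}_1^{\,2})=-1$, so $\rho_1$ does not factor through the congruence completion.
\end{proof}

\appendix

\section{Other varieties}\label{app}

For a general variety, Alexander's trick is not available. Finiteness of \'etale cohomology is a good enough substitute.

\begin{proposition}\label{prop_per}
Let $X$ be a quasi-projective variety over a finite field $k$ of odd order, and let $\Gamma$ act on $X$ over $k$. Then the sequence $w_2(X(k_d))\in H^2(\Gamma,\mathbb{F}_2)$ is periodic in $d$.
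\end{proposition}

\begin{proof}
Let $Y$ be the variety of $4$-tuples of distinct points of $X$, and $M:=\RG_c(\overline{Y},\mathbb{F}_2)$. By Lemma \ref{lem_SW} and Theorem \ref{thm_trace} over $k_d$, the class $w_2(X(k_d))$ is determined by the automorphism $\sigma^d$ of $M$ in the derived category of $\mathbb{F}_2[\Gamma\times\mathfrak{S}_4]$-modules.

The total cohomology of $M$ is finite, so some power $\sigma^m$ acts trivially on it. An endomorphism of a bounded complex which vanishes on cohomology is nilpotent. Hence $\sigma^{m2^j}-1=(\sigma^m-1)^{2^j}=0$ for large $j$.
\end{proof}

\begin{corollary}
Let $A\to k$ be a surjection onto a finite field of odd order. Let $B$ be a finitely generated commutative $A$-algebra which admits an $A$-algebra map $B\to k$. Put $X:=\Spec B[x_1,x_2,x_3]$ and $\Gamma:=\Aut_A(X)$. Define congruence subgroups by the actions on the sets $X(S)$, for finite $A$-algebras $S$. Then $C(\Gamma)$ surjects onto $\prod_{\mathbb{N}}\mathbb{Z}/2$.
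\end{corollary}

\begin{proof}
By Proposition \ref{prop_per}, there are distinct odd primes $d_0,d_1,d_2,\ldots$ for which the classes $w_2(X(k_{d_j}))$ all agree. For $j\geq 1$, consider the double cover of
\[
\Sym(X(k_{d_0}))\times\Sym(X(k_{d_j}))
\]
defined by the sum of the two classes $w_2$. The action of $\Gamma$ lifts to it. This gives a homomorphism $\rho_j$ from $\widehat{\Gamma}$ to the double cover, which sends $C(\Gamma)$ to $\{\pm1\}$.

The set $X(S)$ is a disjoint union of copies of $S^3$, one for each $A$-algebra map $B\to S$. So Lemma \ref{lem_inv}, applied to $E_3(B)\subseteq\Gamma$, yields involutions $u_d\in\overline{\Gamma}$. For a prime $d$, the element $u_d$ acts on $X(k_d)$ by $2d$ disjoint transpositions, and trivially on $X(k_e)$ for all other primes $e$.

Hence for $i,j\geq 1$ we have $\rho_j(\widehat{u}_{d_i}^{\,2})=-1$ exactly when $i=j$. We conclude as in \S\ref{s5}.
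\end{proof}

\begin{example}
The hypothesis $\ell\nmid q$ in Theorem \ref{thm_trace} cannot be dropped, and this is why characteristic two escapes our argument. Take $q=\ell=2$. Let $Y\cong\mathbb{A}^1\times\mathbb{G}_m$ be the variety of pairs of distinct points on the line. Then $\RG_c(\overline{Y},\mathbb{F}_2)=0$. However, $x\mapsto x+1$ is an odd permutation of $\mathbb{F}_2$, so $\theta_{Y(k)}$ is non-zero in degree one by Lemma \ref{lem_SW}.
\end{example}

\end{document}
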